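# Unbounded Arnold diffusion in the elliptic restricted three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the planar restricted three-body problem with arbitrary positive masses and arbitrary eccentricity $0<e_0<1$ of the primaries. We prove that the angular momentum of the massless body can follow any prescribed sequence of large values. In particular it can tend to infinity, and oscillatory motions exist. The splitting of the separatrices is exponentially small and there is no small parameter in the system. We measure the splitting by continuing a reduced action functional to complex times and complex directions of approach.

Keywords: Arnold diffusion, three-body problem, splitting of separatrices, shadowing, oscillatory motions.

## 1 Introduction

We consider a massless body $x=re^{i\varphi}\in\mathbb C$ moving according to
$$
\mathcal H=\frac{|\dot x|^2}{2}-\frac{m_1}{|x-q_1(t)|}-\frac{m_2}{|x-q_2(t)|},\qquad m_1,m_2>0,\quad m_1+m_2=1. \tag{1.1}
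$$
The primaries are $q_1=-m_2Z$ and $q_2=m_1Z$, where
$$
Z=\cos E-e_0+i\sqrt{1-e_0^2}\,\sin E,\qquad t=E-e_0\sin E .
$$
We denote by $p=r^2\dot\varphi$ the angular momentum of the massless body.

For $e_0=0$ the Jacobi integral prevents a nearly parabolic orbit from changing $p$ appreciably. The problem of *Arnold diffusion* is whether this confinement disappears when $e_0>0$. The usual approach treats parabolic orbits as separatrices of infinity, and has three steps.

- *Step (i).* Show that the incoming and outgoing parabolic orbits split.
- *Step (ii).* Show that the resulting homoclinic passages have no common invariant curve, so that they can be chained to move $p$.
- *Step (iii).* Shadow the chain by a true orbit.

We address two questions.

1) For fixed masses and eccentricity, is there an orbit along which $p$ is unbounded?

2) Is there an *oscillatory* orbit, that is, one with $\limsup r=\infty$ and $\liminf r<\infty$?

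Question 1) goes back to the work of Xia [X] and Martínez and Pinyol [MP]. Delshams, Kaloshin, de la Rosa and Seara [DKRS] obtained a prescribed finite drift of $p$ when the eccentricity and the mass ratio are sufficiently small. Guardia, Paradela and Seara [GPS] allowed arbitrary unequal masses, again with an eccentricity that is small in terms of the desired drift. Thus, for a given system, these results give a bounded drift.

Question 2) was answered for the circular problem by Llibre and Simó [LS] for small mass ratios, and by Guardia, Martín and Seara [GMS] for all mass ratios. In the elliptic problem it was answered for small eccentricity in [GMSS]. For the unrestricted problem see [GMPS].

We answer both questions affirmatively **for all $m_1,m_2>0$ and all $0<e_0<1$** (Theorem 4.1 and Corollary 4.1). To our knowledge neither statement was known in this generality. We do not estimate the diffusion time, nor the threshold above which $p$ can be prescribed.

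The obstacle is the following. At angular momentum $G$ the splitting has size roughly $e^{-G^3/3}$. When $e_0G$ is large, many multipoles of the primaries contribute to it, with large cancellations, and no asymptotic formula is available.

Our method comes from Berti and Bolle [BB]. They evaluate the action on pseudo-homoclinic solutions, which have a corner at one instant, and obtain a *homoclinic function* that suffices for shadowing without transversality. They estimate its Fourier coefficients by analytic continuation, after a change of variables close to the identity. We carry out this scheme for parabolic orbits, and we also make the direction $\alpha$ of the parabola complex. When $|{\rm Im}\,\alpha|\approx\log G$, the first harmonic of the homoclinic function can be computed, and it has a zero. The three lines theorem then shows that its modulus is not constant for real $\alpha$. The bound obtained loses a factor $e^{-o(G^3)}$, but it still dominates the second harmonic. This is enough for Step (ii).

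Several other ingredients are borrowed. The transport equation for the splitting and its straightening are in the tradition of Lazutkin and of [LMS], [GMS]. Alternating two homoclinic passages is the mechanism of [DKRS] and [GPS], and [GPS] also uses an interpolating Hamiltonian. The connectedness argument of Section 4 goes back to Sitnikov and Alekseev, see [M].

The paper is arranged as follows. Section 2 constructs the homoclinic function, Section 3 measures the splitting, and Section 4 builds the diffusion orbits. Three technical lemmas are proved in the Appendix.

*Notation.* The masses and $e_0$ are fixed, and all constants depend only on them. The number $b$ is a large parameter, $o(1)$ refers to $b\to\infty$, and
$$L=b^3/3 .$$

## 2 The homoclinic function

### 2.1 Complex parabolas

Put $z=re^{i\varphi}$ and $w=re^{-i\varphi}$. The equations of motion are
$$
\ddot r=\frac{p^2}{r^3}-\frac1{r^2}+V_r,\qquad \dot\varphi=\frac p{r^2},\qquad \dot p=V_\varphi, \tag{2.1}
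$$
where $V=r^{-1}\mathcal V(1/z,1/w,t)$ and
$$
\mathcal V(\zeta_1,\zeta_2,t)=\sum_i m_i(1-q_i\zeta_1)^{-1/2}(1-\bar q_i\zeta_2)^{-1/2}-1 .
$$
The function $\mathcal V$ is holomorphic for small $\zeta_1,\zeta_2,{\rm Im}\,t$. It vanishes to second order at $\zeta_1=\zeta_2=0$, because $\sum m_iq_i=0$.

For $V=0$, the parabola with angular momentum $G$ and pericentre in the direction $\alpha$ is
$$
\tau=\frac{\sigma^3}{6}+\frac{G^2\sigma}{2},\quad r_0=\frac{\sigma^2+G^2}{2},\quad z_0=\frac{e^{i\alpha}}2(G+i\sigma)^2,\quad w_0=\frac{e^{-i\alpha}}2(G-i\sigma)^2 .
$$
Here $\tau$ is the time from pericentre, and $\varphi_0\to\alpha\pm\pi$ as $\tau\to\pm\infty$. The function $\sigma(\tau)$ has square-root singularities at $\pm u_*$, where $u_*=iG^3/3$. We let the parameters vary in
$$
D=\{|{\rm Im}\,\alpha|\le\log b+K,\ \ |G-b|\le\sqrt b\},
$$
where the constant $K\ge10$ is fixed after Lemma 3.3. We put $\kappa=|e^{i\alpha}|$.

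Let $u_0=u_0(G)\approx 2b^3/3$ be the time at which $r_0=b^2$. Let $\Pi$ be the union of the two segments joining $u_0$ to $\pm u_*$. For $u\in\Pi$ and real $s$, we evaluate the parabola at $\tau=u+s$ and set
$$
d_\pm=|\tau\mp u_*|,\qquad d=\min(d_+,d_-),\qquad \delta_\pm=|u\mp u_*| .
$$
Then $d_\pm\asymp\delta_\pm+|s|$. Scaling and the form of the singularities give
$$
|r_0|\asymp\max\big((bd)^{1/2},d^{2/3}\big),\quad |z_0|\asymp\kappa\min\Big(\frac{d_+}b,d_+^{2/3}\Big),\quad |w_0|\asymp\frac1\kappa\min\Big(\frac{d_-}b,d_-^{2/3}\Big). \tag{2.2}
$$
Moreover $|\dot r_0|\lesssim|r_0|/d$, and the two sides are comparable at $s=0$. With $\varepsilon(s)=|z_0|^{-1}+|w_0|^{-1}$, it follows that
$$
\sup_s\frac{\varepsilon^2d^2}{|r_0|^3}+\int_{\mathbb R}\frac{\varepsilon^2\,ds}{b|r_0|}\ \lesssim\ \varpi:=b^{1/2}\big(\kappa^{-2}\delta_+^{-3/2}+\kappa^2\delta_-^{-3/2}\big). \tag{2.3}
$$
We call $u$ *admissible* if $\kappa\delta_+\ge\Lambda b$, $\delta_-/\kappa\ge\Lambda b$ and $\varpi\le1/b$. The constant $\Lambda$ is so large that $\varepsilon(s)$ is then small for all $s$.

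### 2.2 Pseudo-homoclinic solutions

**Lemma 2.1** *Let $(\alpha,G)\in D$, let $u$ be admissible, and let $|{\rm Im}\,t|$ be small. There is a unique $(r,\varphi,p)(s)$ with the following properties.*

*(i) It solves (2.1), with the primaries at time $t+s$, for $s<0$ and for $s>0$. The functions $r,\varphi,p$ are continuous at $s=0$, and*
$$r(0)=r_0(u),\qquad \varphi(-\infty)=\alpha-\pi,\qquad p(+\infty)=G .$$

*(ii)* $\displaystyle\Big|\frac r{r_0}-1\Big|+\Big|\frac pG-1\Big|+\frac{d\,|\dot r-\dot r_0|}{|r_0|}\le C\varpi$ *and* $|\varphi-\varphi_0|\le C\varpi\log b$.

*The solution is holomorphic in $(u,t,\alpha,G)$, periodic in $t$, and real for real data. Replacing $\alpha$ by $\alpha+2\pi$ adds $2\pi$ to $\varphi$. As $|s|\to\infty$, its Kepler energy is $O(s^{-2})$ and $r=(9/2)^{1/3}|s|^{2/3}+O(1)$. The same holds for any $\mathcal V$ with the properties stated after (2.1).*

*Proof.* See the Appendix. ∎

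Write $\dot r^\pm=\dot r(0^\pm)$, $G^-=p(-\infty)$ and $\alpha^+=\varphi(+\infty)-\pi$. Let $\mathcal L$ be the Lagrangian of (2.1) and $\mathcal L_0$ the Kepler Lagrangian. Define
$$
\mathcal A(u,t,\alpha,G)=\int_{\mathbb R}\big(\mathcal L(x,\dot x,t+s)-\mathcal L_0(x_0,\dot x_0)\big)\,ds-G(\alpha^+-\alpha).
$$
The integrand is $O(|s|^{-4/3})$, so the integral converges.

**Lemma 2.2** *We have*
$$
d\mathcal A=(\dot r^--\dot r^+)\,d\big(r_0(u)\big)+\frac{(\dot r^+)^2-(\dot r^-)^2}{2}\,dt+(G-G^-)\,d\alpha-(\alpha^+-\alpha)\,dG. \tag{2.4}
$$
*If $V$ depends on a parameter $\theta$, then $\partial_\theta\mathcal A=\int\partial_\theta V\,ds$ along the solution. In particular*
$$
\partial_t\mathcal A=\int\partial_tV\,ds=O(b\varpi). \tag{2.5}
$$

*Proof.* Apply the first variation formula on each half-line. At infinity the terms $\dot r\,dr$ vanish, since $dr=O(1)$ by Cauchy's estimate. The terms $p\,d\varphi$ give $G\,d\alpha^+-G^-d\alpha$, and for the Kepler parabola they cancel. At $s=0$ only the jump of $\dot r$ contributes, because $p$ is continuous.

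Finally, $\mathcal H$ vanishes at $s=\pm\infty$ and $\dot{\mathcal H}=-\partial_tV$. Hence $\int\partial_tV\,ds$ equals the jump of $\mathcal H$ at $s=0$, which is the coefficient of $dt$ in (2.4). The bound follows from (2.3). ∎

For fixed $(\alpha,G)$, formula (2.4) gives a scalar transport equation:
$$
\partial_t\mathcal A+(1+a)\,\partial_u\mathcal A=0,\qquad a=\frac{\dot r^++\dot r^-}{2\dot r_0(u)}-1=O(\varpi). \tag{2.6}
$$

## 3 Splitting of separatrices

### 3.1 The change of coordinates

Let $\Pi(\delta,\delta')$ be what remains of $\Pi$ after removing the fraction $\delta/b^3$ of the upper segment at $u_*$ and the fraction $\delta'/b^3$ of the lower segment at $-u_*$. We use three paths, all consisting of admissible points.

| Path | Range of $\kappa$ | Bound on $\varpi$ |
|---|---|---|
| $\Pi_0=\Pi(b^{2.8},b^{2.8})$ | all of $D$ | $Cb^{-1.7}$ |
| $\Pi_1=\Pi(b^{1.5},b^{2.8})$ | $\kappa\ge e^{-1}$ | $Cb^{-1.7}$ |
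| $\Pi_2=\Pi(\Lambda',b^{2.8})$ | $\kappa\ge e^{-K}b$ | $Cb^{-1.5}$ |

Here $\Lambda'$ is a large constant. On a given path, $\varpi$ denotes the bound in the table.

**Lemma 3.1** *On each of these paths there is a solution $\xi=u-t+\chi(u,t)$ of (2.6), holomorphic in $(\alpha,G)$, with $\chi$ periodic in $t$. If $\chi_0(u)$ is the mean of $\chi$, then*
$$
\chi_0(u_0)=0,\qquad |\chi_0|\lesssim b^3\varpi,\qquad |\chi-\chi_0|+|\partial_t\chi|+|\partial_u\chi|\lesssim\varpi .
$$
*With $\xi$ taken on $\Pi_0$,*
$$
\mathcal A(u_0,t,\alpha,G)=\Phi(\xi,\alpha,G)=\sum_k\Phi_k(\alpha,G)e^{ik\xi},\qquad |\Phi_k|\le e^{-|k|(L-Cb^{2.8})}\quad(k\ne0). \tag{3.1}
$$
*The $\Phi_k$ are holomorphic in $D$, and $\xi(u_0,t)$ and $\Phi$ are real for real data. For each of the three paths, and each $u$ on it,*
$$
g:=\Phi_{-1}=\frac1{2\pi i}\int_0^{2\pi}e^{i\xi}\,\partial_t\mathcal A\,dt+O(e^{-1.9L}). \tag{3.2}
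$$

*Proof.* We must solve $(\partial_u+\partial_t)\chi=-a(1+\partial_u\chi)$, where $\partial_u$ is the derivative along the path. Use the algebra norm $\|F\|=\sum_k\sup_u|F_k(u)|$, where $F_k$ are the Fourier coefficients in $t$. By analyticity in $t$, $\|a\|\lesssim\varpi$.

A solution of $(\partial_u+\partial_t)\chi=F$ is given by
$$\chi_k(u)=\int_{u_k}^ue^{-ik(u-u')}F_k(u')\,du',$$
where $u_k$ is the upper end of the path for $k>0$, the lower end for $k<0$, and $u_0$ for $k=0$. Along the path $|du|\lesssim|d\,{\rm Im}\,u|$. Hence $|k\chi_k|\lesssim\sup|F_k|$, and $\|\partial_u\chi\|+\|\partial_t\chi\|\lesssim\|F\|$. The contraction mapping theorem gives $\chi$. Reality follows from the symmetry of $\Pi_0$.

The map $\xi$ is $C^1$-close to $u-t$, so it embeds the cylinder (path) $\times\,\mathbb R/2\pi\mathbb Z$ in $\mathbb C/2\pi\mathbb Z$. Its image contains $|{\rm Im}\,\xi|\le L-Cb^{2.8}$. Every periodic solution of (2.6) has differential proportional to $d\xi$, and is therefore a holomorphic function of $\xi$. This gives the expansion (3.1), with
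$$\Phi_k=-\frac1{2\pi ik}\int_0^{2\pi}e^{-ik\xi}\,\partial_t\mathcal A\,dt\qquad(k\neq0)$$
for every $u$ on the path. Evaluating at the appropriate end and using (2.5) gives the bound in (3.1). It also proves (3.2) for $\Pi_0$.

Let $\xi'$ belong to $\Pi_1$ or $\Pi_2$. The integral in (3.2) is again independent of $u$, so we evaluate it at $u_0$. The function $\xi'-\xi$ is a periodic solution of (2.6) on $\Pi_0$, of size $O(b^2)$, with mean zero at $u_0$. Its Laurent expansion shows that it is $O(e^{-0.99L})$ at $u_0$. At that point also $\partial_t\mathcal A=O(e^{-0.99L})$ and $|e^{i\xi}|=e^{O(b^{2.5})}$. This proves (3.2). ∎

We call $\Phi$ the *homoclinic function*. For real data,
$$
\Phi=\Phi_0+2\,{\rm Re}(ge^{-i\xi})+O(e^{-1.9L}), \tag{3.3}
$$
and this estimate may be differentiated twice in all variables.

### 3.2 The mean term

**Lemma 3.2** *There is $c_0>0$ such that $\Phi_0=c_0G^{-3}+O(b^{-4})$ in $D$.*

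*Proof.* By (3.1) it suffices to estimate $\mathcal A$ at $u=u_0$, where $\varpi\lesssim b^{-2}$. By reality we may assume $\kappa\ge1$. Let $\bar V$ and $\bar{\mathcal V}$ be the averages in $t$, and put $V^\flat=r^{-1}\bar{\mathcal V}(0,1/w)$.

We first show that $\mathcal A=0$ for the potential $V^\flat$. For $0\le\theta\le1$, the total potential $1/r+\theta V^\flat$ has the form $z^{-1/2}B(w)$. It is autonomous, so both halves of the pseudo-homoclinic solution have zero energy, and there is no corner. The equations
$$\ddot w=-z^{-3/2}B,\qquad \dot z\dot w=2z^{-1/2}B$$
show that $\dot wz^{1/2}$ is a nonzero constant. Write $V^\flat=z^{-1/2}B_1(w)$, where $B_1$ is a series in $w^{-k-1/2}$ with $k\ge2$. Then
$$\partial_\theta\mathcal A=\int V^\flat ds={\rm const}\int B_1(w)\,dw=0,$$
because $w\to\infty$ at both ends. Since $\mathcal A=0$ for $\theta=0$, the claim follows.

Now interpolate linearly between $V^\flat$ and $V$. By Lemma 2.2 we must integrate $(V-\bar V)+(\bar V-V^\flat)$ along solutions satisfying Lemma 2.1(ii).

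The first term has mean zero in time. Since $|\dot z/z|+|\dot w/w|\lesssim b^{-3}$, one integration by parts bounds its integral by $Cb^{-3}\cdot b\varpi\lesssim b^{-4}$.

The second term is $O(|r|^{-3})$, because $|z|\gtrsim|w|$. We may therefore integrate it along the parabola, with an error $O(b^{-5}\log b)$. The monomials $r^{-1}z^{-k}$ contribute multiples of $\int(G+i\sigma)^{-2k}d\sigma=0$. The monomial $r^{-1}(zw)^{-1}$ has coefficient $\frac14\langle\sum m_i|q_i|^2\rangle>0$, the brackets denoting the time average, and $\int r_0^{-3}d\tau=2\pi G^{-3}$. The remaining monomials sum to $O(|r|^{-3}/b)$ and contribute $O(b^{-4})$. ∎

### 3.3 The first harmonic

Define the entire function
$$
f(\lambda)=\frac1{2\pi}\int_0^{2\pi}\big(m_1e^{\lambda q_1(t)}+m_2e^{\lambda q_2(t)}\big)e^{-it}\,dt .
$$

**Lemma 3.3** *The function $f$ is not identically zero, and it has a zero $\lambda_0\ne0$.*

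*Proof.* We have $f(\lambda)=m_1f_0(-m_2\lambda)+m_2f_0(m_1\lambda)$, where $f_0(\lambda)=\frac1{2\pi}\int e^{\lambda Z-it}dt$. With $\zeta=e^{iE}$,
$$Z=A\zeta+B\zeta^{-1}-e_0,\qquad e^{-it}=\zeta^{-1}e^{e_0(\zeta-1/\zeta)/2},$$
where $A,B=(1\pm\sqrt{1-e_0^2})/2$. Integrating by parts and taking residues,
$$
f_0(\lambda)=\frac{\lambda}{2\pi i}\oint e^{\lambda Z-it}dZ=\lambda e^{-e_0\lambda}\Big(A\,I_0(\varrho)-B\frac{a_1}{a_2}I_2(\varrho)\Big).
$$
Here $a_1=A\lambda+e_0/2$, $a_2=B\lambda-e_0/2$, $\varrho=2\sqrt{a_1a_2}$, and $I_0,I_2$ are modified Bessel functions.

For large real $|\lambda|$ we have $\varrho=e_0|\lambda|+O(1)$ and $0<I_2<I_0\le e^\varrho$. Hence $f_0=O(\lambda)$ as $\lambda\to+\infty$. As $\lambda\to-\infty$ we have $0<Ba_1/a_2\le A(1-c/|\lambda|)$, so $|f_0|\ge ce^{e_0|\lambda|}$.

Thus $f$ grows exponentially in both real directions. It is of exponential type. If it had no nonzero root, Hadamard's theorem would give $f=C\lambda^ke^{c'\lambda}$, which cannot grow exponentially in both directions. ∎

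We now fix $K=10+|\log|\lambda_0||$.

**Lemma 3.4** *If $\kappa\ge e^{-1}$, then $|g\,e^{G^3/3}|\le e^{Cb^{1.5}}$. If $\kappa\ge e^{-K}b$, then uniformly*
$$
g=\sqrt{2\pi/G}\;e^{-G^3/3+i\chi_*}\big(f(Ge^{-i\alpha})+o(1)\big), \tag{3.4}
$$
*where $\chi_*(\alpha,G)$ is holomorphic and $O(b^{1.5})$.*

*Proof.* The first bound is (3.2) evaluated at the upper end of $\Pi_1$.

For the second, evaluate (3.2) at the upper end $u$ of $\Pi_2$, and let $\chi_*=\chi_0(u)$. Put $\lambda=Ge^{-i\alpha}$, which stays in a compact subset of $\mathbb C\setminus\{0\}$. Put also $\zeta=i(u+s-u_*)$, so that ${\rm Re}\,\zeta\asymp\Lambda'$. For bounded $s$, Lemma 2.1 and the formulas for the parabola give
$$z=\frac\zeta\lambda(1+o(1)),\qquad r=(2G\zeta)^{1/2}(1+o(1)),\qquad 1/w=O(1/b).$$
By (2.2), $b^{1/2}|\partial_tV|\lesssim b^{1/2}\varepsilon^2/|r_0|$ is bounded by $Cd^{-5/2}$ plus a function whose integral is $O(b^{-1/2})$. Dominated convergence in (2.5) yields
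$$
(2G)^{1/2}\partial_t\mathcal A=\sum_{k\ge2}\frac{\Gamma(k+\frac12)}{k!\sqrt\pi}\lambda^k\int_{\mathbb R}\dot\mu_k(t+s)\,\zeta^{-k-1/2}ds+o(1),\qquad \mu_k=\sum_im_iq_i^k .
$$
The series converges because $\Lambda'$ is large.

At this point $e^{i\xi}=e^{i\chi_*}e^{i(u-t)}(1+o(1))$. Integration in $t$ therefore selects the coefficient of $e^{it}$ in $\mu_k$. Hankel's formula gives
$$\int_{\mathbb R} e^{i(u+s)}\zeta^{-k-1/2}ds=\frac{2\pi\, e^{-G^3/3}}{\Gamma(k+\frac12)} .$$
Summing over $k$ gives (3.4). The terms $k=0,1$ of $f$ vanish, and the error in (3.2) is negligible. ∎

**Remark 3.1** For $e_0=0$ one has $f\equiv0$. Lemma 3.3 is the only place where $e_0>0$ is used.

### 3.4 The splitting along the invariant curves

The function $\Phi_0$ generates the exact symplectic map
$$
S:\ (\alpha,\ G-\partial_\alpha\Phi_0)\longmapsto(\alpha-\partial_G\Phi_0,\ G),
$$
where the derivatives are taken at the *mixed point* $(\alpha,G)$. By Lemma 3.2 and Cauchy's estimates, $S$ is $O(b^{-4})$-close to the identity on a slightly smaller domain, and it advances $\alpha$ by $3c_0b^{-4}(1+o(1))$.

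We use the following averaging theorem [N], [BG], [KP]. *Suppose a real analytic exact symplectic map $S$ of the cylinder is $\epsilon$-close to the identity on the complex $1$-neighbourhood of a set. Then on the $\frac12$-neighbourhood there is a real analytic Hamiltonian whose vector field is $S-{\rm id}+O(\epsilon^2)$ and whose time-one map is $S+O(e^{-c/\epsilon})$.*

In our case this Hamiltonian is $-\Phi_0+O(b^{-7})$. Writing it as $-c_0J^{-3}$, we obtain
$$
J=G+O(1),\qquad J\circ S-J=O(e^{-cb^4}), \tag{3.5}
$$
for $|{\rm Im}\,\alpha|\le\log b+K-3$ and $|G-b|\le\sqrt b/3$. Put $\tilde J(\alpha,G)=J(\alpha,G-\partial_\alpha\Phi_0)$. By Cauchy's estimate, $\partial_G\tilde J=1+o(1)$ for $|G-b|\le\sqrt b/4$.

For real $I=b+O(1)$, the level set $\tilde J=I$ is therefore a graph $G=G_I(\alpha)=b+O(1)$. It is holomorphic for $|{\rm Im}\,\alpha|\le Y:=\log b+K-4$. Its $k$-th Fourier coefficient is then $O(b^{-|k|})$ for $k\neq0$, so
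$$
G_I(\alpha)=\bar G_I+O(1/b)\quad(|{\rm Im}\,\alpha|\le1),\qquad \partial_I\bar G_I=1+o(1). \tag{3.6}
$$
Define
$$\gamma(\alpha)=\gamma_I(\alpha)=g(\alpha,G_I(\alpha)),\qquad m=\max_{\mathbb R}|\gamma| .$$

**Theorem 3.1** *With $N=Cb^{1.5}\log b$, we have*

*(i) $m\ge e^{-L-Cb^2}$, and $|\gamma|\le e^Nm$ for $|{\rm Im}\,\alpha|\le1$;*

*(ii) $\max_{\mathbb R}\big|(|\gamma|^2)'\big|\ge e^{-2L-b^{2.9}}$.*

*Proof.* (i) Let $\tilde\gamma=\gamma\,e^{G_I^3/3}$. By Lemma 3.4, $|\tilde\gamma|\le e^{Cb^{1.5}}$ for $-Y\le{\rm Im}\,\alpha\le1$. By (3.4), $|\tilde\gamma|\ge e^{-Cb^{1.5}}$ at a point where $be^{-i\alpha}$ is a fixed number near $\lambda_0$ that is not a root of $f$. This point is at distance at least $1$ from the line ${\rm Im}\,\alpha=-Y$. The three lines theorem gives $\max_{\mathbb R}|\tilde\gamma|\ge e^{-Cb^{1.5}Y}$.

By (3.6), for $|{\rm Im}\,\alpha|\le1$ we have $G_I^3=\bar G_I^3+O(b)$. Also $\bar G_I^3/3=L+O(b^2)$. This proves (i).

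(ii) By (3.4) and Rouché's theorem, $\gamma$ has a zero $\alpha_0$ with $be^{-i\alpha_0}=\lambda_0+o(1)$. In particular $|{\rm Im}\,\alpha_0|\le Y-5$. The function $P(\alpha)=\gamma(\alpha)\overline{\gamma(\bar\alpha)}$ is holomorphic, equals $|\gamma|^2$ on $\mathbb R$, and vanishes at $\alpha_0$.

By (3.1), $|P'|\le M:=e^{-2L+Cb^{2.8}}$ for $|{\rm Im}\,\alpha|\le Y-1$. Let $M_1=\max_{\mathbb R}|P'|$. The three lines theorem gives $|P'|\le M(M_1/M)^{1/Y}$ for $|{\rm Im}\,\alpha|\le Y-2$. Integrating $P'$ from $\alpha_0$ to the real axis,
$$m^2\le CY\,M\,(M_1/M)^{1/Y}.$$
Together with (i), this gives $M_1\ge Me^{-Cb^{2.8}\log b}$, which proves (ii). ∎

The function $\gamma$ may have real zeros. The following lemma limits their effect.

**Lemma 3.5** *Let $F$ be holomorphic and $2\pi$-periodic for $|{\rm Im}\,\alpha|\le1$. Suppose $|F|\le e^nM$ there, where $M=\max_{\mathbb R}|F|>0$ and $n\ge1$. Then $|F'|\le CnM$ and $|F''|\le Cn^2M$ on $\mathbb R$. Moreover there are at most $Cn$ points modulo $2\pi$ such that $|F(\alpha)|\ge M(\epsilon/C)^{Cn}$ whenever $\alpha$ is real and at distance at least $\epsilon\in(0,1)$ from them.*

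*Proof.* See the Appendix. ∎

## 4 The shadowing theorem

From now on all parameters are real.

### 4.1 Passages and excursions

Let $\Sigma_b$ be the section $\{r=b^2,\ \dot r>0\}$ of the extended phase space. Consider a point of $\Sigma_b$ with $|p-b|\le\sqrt b/2$. By Lemma 2.1 and Cauchy's estimates, there is a unique $(\alpha,G)$ such that the pseudo-homoclinic solution with data $(u_0,t,\alpha,G)$ has the same $\varphi$ and $p$ at $s=0$. We attach to the point the phase $\xi=\xi(u_0,t)$, the *labels*
$$X^-=(\alpha,G^-),\qquad X^+=(\alpha^+,G),$$
and the *energies*
$$h^\pm=\tfrac12\big(\dot r^2-(\dot r^\pm)^2\big).$$
Thus $h^+=0$ means that the orbit escapes parabolically, with asymptotic data $X^+$.

**Lemma 4.1** *Let $|G-b|\le3$ and $I=\tilde J(\alpha,G)$. Then*
$$
h^+-h^-=(1+o(1))\big(2\,{\rm Im}(\gamma_I(\alpha)e^{-i\xi})+O(e^{-1.9L})\big), \tag{4.1}
$$
$$
J(X^+)-J(X^-)=2(1+o(1))\,{\rm Re}\big(\gamma_I'(\alpha)e^{-i\xi}\big)+O\big(e^{-1.8L}+b^2|h^+-h^-|\big). \tag{4.2}
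$$
*Moreover, up to $O(e^{-0.99L})$, we have $X^+=S(X^-)$, and $(\alpha,G)$ is the mixed point of $X^-$.*

*Proof.* By (2.4), $h^+-h^-=-\partial_t\mathcal A=(1+o(1))\Phi_\xi$. With (3.3) this gives (4.1).

The radius $r_0(u_0)=b^2$ is fixed, and the derivatives of $\xi$ with respect to $(\alpha,G)$ are $O(b^2)$. Hence (2.4) gives
$$X^-=(\alpha,\,G-\Phi_\alpha)+O(b^2|\Phi_\xi|),\qquad X^+=(\alpha-\Phi_G,\,G)+O(b^2|\Phi_\xi|).$$
This proves the last assertion.

Put $F=\Phi-\Phi_0$, and let $X_0^\pm$ be the points obtained by replacing $\Phi$ with $\Phi_0$. By (3.5) and Taylor's formula, up to the error in (4.2),
$$J(X^+)-J(X^-)=J_G(X_0^-)F_\alpha-J_\alpha(X_0^+)F_G .$$
We have $\tilde J=J(X_0^-)=J(X_0^+)+O(e^{-cb^4})$. Differentiate the first equality in $G$ and the second in $\alpha$. With $\nu=1-\partial^2_{\alpha G}\Phi_0$, we get
$$\tilde J_G=\nu J_G(X_0^-),\qquad \tilde J_\alpha=\nu J_\alpha(X_0^+)+O(e^{-cb^4}).$$
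The expression above is therefore $\nu^{-1}\tilde J_G\,(F_\alpha+G_I'F_G)$, up to a negligible error. Now apply (3.3). ∎

**Lemma 4.2** *Let $|b'-b|\le1$. Consider a point of $\Sigma_{b'}$ with $|G-b|\le3$ and $-b^{-5}\le h^+=h<0$. Its orbit reaches a distance comparable to $1/|h|$, returns, and passes a pericentre at $r\approx b^2/2$. It then crosses $\Sigma_b$ transversally, after a time $2\pi(2|h|)^{-3/2}(1+o(1))$. At the new crossing,*
$$h^-_{\rm new}=h\,(1+O(b^{-4})),\qquad X^-_{\rm new}=X^++O(b^3|h|),$$
*with angles taken modulo $2\pi$. Throughout this time $p=G+o(1)$.*

*Proof.* See the Appendix. ∎

### 4.2 The diffusion orbit

By a *$b$-arc* we mean a continuous family of solutions, indexed by a compact interval, together with a continuously varying crossing of some $\Sigma_{b'}$, $|b'-b|\le1$, such that:

- the crossing time varies by less than $2\pi$;
- $h^+$ takes values in $[-e^{-1.17L},0]$, and goes from one end of this interval to the other;
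- the labels $X^+$ form a set of diameter at most $e^{-0.95L}$.

**Lemma 4.3** *Take a $b$-arc whose labels satisfy $|G-b|\le2$, a sign $\pm$, and a number $R$. Some subfamily, at a later crossing of $\Sigma_b$, has the following properties.*

*(i) It contains a $b''$-arc for every $b''$ with $|b''-b|\le1$.*

*(ii) Along each of its solutions, $\pm J(X^+)$ has increased by at least $e^{-1.01L}$ and at most $e^{-0.9L}$.*

*(iii) Between the two crossings, $p$ has varied by $o(1)$ and $r$ has exceeded $R$.*

*Proof.* We treat the sign $+$. The other sign is handled by reversing the choice of phase in Step 2.

**Step 1: the reference orbit.** Let $X_0$ be one of the labels of the arc. Put $X_j=S^j(X_0)$, $I=J(X_0)$ and $\gamma=\gamma_I$. Let $\alpha_j$ be the angle of $X_j$, and put $\gamma_j=\gamma(\alpha_j)$. The spacing of the $\alpha_j$ is comparable to $b^{-4}$. We consider only the $O(b^4)$ indices of the first three turns.

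Number the next crossings of $\Sigma_b$ by $j=0,1,\dots$, and suppose that all the energies involved are $O(e^{-1.15L})$, as they will be. The Lipschitz constant of $S$ is $1+O(b^{-4})$. By Lemmas 4.1 and 4.2, the incoming label at crossing $j$ is therefore $X_j+O(e^{-0.9L})$. In (4.1) and (4.2) we may thus use $\gamma_j$ and $\gamma'(\alpha_j)$, with errors $O(e^{-1.8L})$.

Call $j$ *weak* if $|\gamma_j|<e^{-1.1L}$. By Theorem 3.1(i) and Lemma 3.5, with $\epsilon$ a small multiple of $b^{-4}$, there are $O(N)$ weak indices. We can therefore make two choices.

- Choose $n$ in the third turn such that neither $n-1$ nor $n$ is weak.
- Choose $\eta\in[e^{-1.5L},e^{-1.2L}]$ such that no $|\gamma_j|$ lies in $[b^{-5}\eta,b^5\eta]$. This is possible by the pigeonhole principle, since $N\log b=o(L)$.

Call $j$ *active* if $|\gamma_j|>b^5\eta$, and *passive* otherwise. Every passive index is weak.

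**Step 2: selection of a phase.** Suppose that a family reaches crossing $j$ with $-3\eta'\le h^-<0$, where $e^{-1.5L}\le\eta'\le b^{-5}|\gamma_j|$. Suppose also that its arrival times vary by more than $6\pi$.

Choose $\xi_j$ with $\gamma_je^{-i\xi_j}=\pm|\gamma_j|$, taking the sign for which
$${\rm Re}\big(\gamma'(\alpha_j)e^{-i\xi_j}\big)=\big|\,|\gamma|'(\alpha_j)\big| .$$
On some subfamily, $\xi$ runs over the interval $|\xi-\xi_j|\le10\eta'/|\gamma_j|$ modulo $2\pi$. By (4.1), $h^+$ is positive at one end of this subfamily and less than $-2\eta'$ at the other. Hence there is a smaller subfamily on which $h^+$ runs over $[-2\eta',0]$ and vanishes only at an endpoint.

**Step 3: the construction.** Start with a part of the given arc on which $h^+$ runs over $[-2\eta,-\eta]$.

At a passive crossing keep the whole family. By (4.1) and Lemma 4.2, the $O(N)$ passive crossings and their excursions change the energies by $o(\eta)$ in total. So all solutions keep returning. One endpoint of the family has energy close to $-\eta$ and the other close to $-2\eta$. By the formula for the return time, the arrival times at the next active crossing vary by more than $6\pi$.

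At an active crossing $j<n-1$, apply Step 2 with $\eta'=\eta$. Then keep a part on which $h^+$ runs over $[-2\eta,-\eta]$.

At crossing $n-1$, apply Step 2 with $\eta'=\eta$, and keep a very short part adjacent to the endpoint where $h^+=0$. On this part the labels are as close to constant as we wish, and the excursions exceed $R$. The return times are unbounded near that endpoint.

At crossing $n$, apply Step 2 with $\eta'=e^{-1.15L}$. The outgoing labels now have diameter $O(e^{-0.99L})$. This proves (i), because replacing $b$ by $b''$ changes $L$ by $o(L)$. Property (iii) follows from (3.6) and Lemma 4.2.

**Step 4: the gain.** By (4.2) and Lemma 4.2, a crossing that is not weak, together with the preceding excursion, increases $J$ by at least
$$\big|\,|\gamma|'(\alpha_j)\big|-e^{-1.04L}.$$
A weak crossing decreases $J$ by at most $CNm+e^{-1.04L}$, by Lemma 3.5. There are two cases.

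*No index is weak.* Apply Lemma 3.5 to $P'$, where $P=|\gamma|^2$ on $\mathbb R$. By Theorem 3.1(ii), its hypothesis holds with exponent $O(b^{2.9})$, which is $o(b^4)$. Hence $|P'(\alpha_j)|\ge\frac12\max_{\mathbb R}|P'|$ for some $j\le n$. For this index,
$$\big|\,|\gamma|'(\alpha_j)\big|=\frac{|P'(\alpha_j)|}{2|\gamma_j|}\ge e^{-L-2b^{2.9}} .$$
This exceeds $e^{-1.01L}$ plus the sum of all the errors.

*Some index is weak.* Then the first two turns contain an interval on which $|\gamma|\ge m/2$ and $|\gamma|$ goes from $m$ to $m/2$. On this interval $|\gamma|'=O(Nm)$ and $|\gamma|''=O(N^2m)$. Comparing the sum with an integral, the crossings in this interval gain at least $cb^4m-CN^2m$. All the weak crossings together lose at most $CN^2m$, apart from the errors. Since $N^2=O(b^3\log^2b)$, the net gain is at least $m\ge e^{-1.01L}$.

The upper bound in (ii) follows from (4.2) and (3.1). ∎

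**Theorem 4.1** *Let $m_1,m_2>0$ with $m_1+m_2=1$, and let $0<e_0<1$. There is $G_*>0$ with the following property. For every sequence $G_0,G_1,\dots$ in $[G_*,\infty)$, there are times $t_0<t_1<\dots\to\infty$ and a collision-free solution of (1.1) on $[t_0,\infty)$ such that, for all $k$:*

*(i) $|p(t_k)-G_k|\le1$ and $r(t_k)\le2G_k^2$;*

*(ii) on $[t_k,t_{k+1}]$ we have $\min(G_k,G_{k+1})-2\le p\le\max(G_k,G_{k+1})+2$;*

*(iii) $r\ge k$ at some time in $[t_k,t_{k+1}]$.*

*Proof.* Take $b=G_0$. Fix $t$, $\alpha$ and $G=b$ on $\Sigma_b$, and vary $\dot r$. This gives an initial $b$-arc.

Keep $b$ fixed and apply Lemma 4.3 repeatedly with the same sign. The value of $J$ moves monotonically, in steps of size between $e^{-1.01L}$ and $e^{-0.9L}$. By (3.6), the angular momentum follows it up to $O(1/b)$. After finitely many applications, we can thus bring the angular momentum within $o(1)$ of any prescribed point of $[b-1,b+1]$. By Lemma 4.3(i) we may then take that point as the new value of $b$.

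In finitely many such stages we pass from $G_k$ to $G_{k+1}$. We apply Lemma 4.3 at least once on the way, with $R=k$, and we let $t_{k+1}$ be the time of the last crossing.

The families obtained are indexed by nested nonempty compact intervals. A point of their intersection gives the required solution. It is collision-free because all its pericentres are at distance at least $G_*^2/3$. ∎

**Corollary 4.1** *For all positive masses and all $0<e_0<1$, system (1.1) has:*

*(i) a solution with $p(t)\to+\infty$;*

*(ii) an oscillatory solution with bounded angular momentum;*

*(iii) an oscillatory solution with $\limsup p=+\infty$.*

*Proof.* For (i) take $G_k=G_*+k$. For (ii) take $G_k=G_*$. For (iii) alternate the two choices. ∎

## 5 Appendix

**Proof of Lemma 2.1.** Write $r=r_0(1+\rho)$, $\varphi=\varphi_0+\vartheta$, $p=G(1+\beta)$ and $y=r_0\rho$. The problem becomes
$$
\beta=-\frac1G\int_s^\infty V_\varphi,\qquad \vartheta=\int_{-\infty}^s\frac G{r_0^2}\Big(\frac{1+\beta}{(1+\rho)^2}-1\Big),
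$$
$$
\ddot y-\Big(\frac2{r_0^3}-\frac{3G^2}{r_0^4}\Big)y=F:=V_r+\frac{2G^2\beta}{r_0^3}+Q,\qquad y(0)=0 .
$$
By (2.2), $|r_0|^{-2}+b^2|r_0|^{-3}\lesssim|r_0|/d^2$. Hence the nonlinear remainder satisfies $|Q|\lesssim|r_0|d^{-2}(|\rho|+|\beta|)^2$.

The homogeneous equation has the solutions
$$
\psi_1=\dot r_0=\frac\sigma{r_0},\qquad \psi_2=\frac\sigma{r_0}\int_{\sigma(u)}^\sigma\frac{r_0^3}{\sigma^2}\,d\sigma .
$$
Their Wronskian is $1$, and $\psi_2$ vanishes at $s=0$. The integrand is even in $\sigma$, so $r_0\psi_2$ is a polynomial of degree $6$ in $\sigma$. We claim that
$$|\psi_1|\lesssim|r_0|/d,\qquad |\psi_2|\lesssim d^2/|r_0| .$$
The first bound is known. For $d\gtrsim b^3$ the second follows by scaling, since $|\sigma(u)|\asymp b$. For $d\ll b^3$, both $u$ and $u+s$ are near the same singular point. There $|\sigma|\asymp b$ and $d\sigma=dr_0/\sigma$, so $|r_0\psi_2|\lesssim|r_0|^4/b^2\asymp d^2$. By Cauchy's estimate, one derivative costs a factor $1/d$.

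For $s>0$, the solution with $y(0)=0$ and $y=O(|r_0|)$ is
$$
y=-\psi_1\int_0^s\psi_2F-\psi_2\int_s^\infty\psi_1F ,
$$
and the formula for $s<0$ is analogous. We have $|s|\lesssim d$ and $\int_s^\infty|r_0|^2d^{-3}\lesssim|r_0|^2d^{-2}$. Therefore $|F|\le M|r_0|/d^2$ implies $|y|+d|\dot y|\lesssim M|r_0|$.

For small $\rho$ and $\vartheta$ we have $|V_r|\lesssim\varepsilon^2/|r_0|^2$ and $|V_\varphi|\lesssim\varepsilon^2/|r_0|$. The same bounds hold for the derivatives of these functions with respect to $\rho$ and $\vartheta$. Also $\int b|r_0|^{-2}ds\lesssim\log b$.

Given $(\rho,\vartheta)$, compute in turn $\beta$, a new $\rho$, and a new $\vartheta$. By (2.3), this map preserves the set $\|\rho\|_\infty\le C\varpi$, $\|\vartheta\|_\infty\le C'\varpi\log b$, and its Lipschitz constant is $O(\varpi\log b)$. Its fixed point gives (i) and (ii). The iteration is holomorphic in the parameters, and uniqueness gives periodicity and reality.

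Finally, the Kepler energy $\mathcal E$ tends to zero at infinity and $\dot{\mathcal E}=O(|s|^{-3})$. So $\mathcal E=O(s^{-2})$. Integrating $\dot r^2=2\mathcal E+2/r-p^2/r^2$ gives $r=(9/2)^{1/3}|s|^{2/3}+O(1)$. ∎

**Proof of Lemma 3.5.** By the three lines theorem, $|F|\le eM$ for $|{\rm Im}\,\alpha|\le1/n$. Cauchy's estimates give the bounds on the derivatives.

By Jensen's inequality in an annulus, $F$ has $O(n)$ zeros $\alpha_k$, modulo $2\pi$, with $|{\rm Im}\,\alpha_k|\le1/2$. Put $F_1=F/\prod_k(e^{i\alpha}-e^{i\alpha_k})$. By the maximum principle, $|F_1|\le e^{Cn}M$ in the whole strip. Also $|F_1|\ge e^{-Cn}M$ at some real point, and $F_1$ has no zeros for $|{\rm Im}\,\alpha|<1/2$. Harnack's inequality for $\log(e^{Cn}M/|F_1|)$ gives $|F_1|\ge e^{-C'n}M$ on $\mathbb R$. Multiplying by the product proves the last assertion. ∎

**Proof of Lemma 4.2.** Rescale lengths by $b^2$ and time by $b^3$, and put $\hat h=b^2h$. In these units the equation is Kepler's, plus a force of size $O(b^{-4}r^{-4})$ whose gradient is $O(b^{-4}r^{-5})$.

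Let $\mathcal K=(\mathcal E,p,W)$ consist of the Kepler energy, the angular momentum, and the Laplace vector
$$W=e^{i\varphi}(p^2/r-1-ip\dot r).$$
While $|\dot x|\lesssim r^{-1/2}$, their time derivatives are respectively
$$O(b^{-4}r^{-9/2}),\qquad O(b^{-4}r^{-3}),\qquad O(b^{-4}r^{-7/2}).$$
If position and velocity change by a relative amount $\epsilon$, these derivatives change by $\epsilon$ times the same bounds.

Allow for the moment either sign of $h$, with $0<|h|\le b^{-4}$. Compare the orbit, at equal times, with the outgoing parabolic half of the pseudo-homoclinic solution through the same $(t,r,\varphi,p)$. Initially the two values of $\mathcal K$ differ by $O(|\hat h|)$, and the two Kepler energies differ by exactly $\hat h$.

Suppose that this difference remains $O(|\hat h|)$ and that $r\le c/|\hat h|$. The equation $\dot r^2=2\mathcal E+2/r-p^2/r^2$, in which $\dot r\asymp r^{-1/2}$, shows that the radii differ by $O(|\hat h|r^2)$. The formula for $W$ then shows that positions and velocities differ by a relative amount $O(|\hat h|r)$. Since $dt\asymp r^{1/2}dr$, the difference of the two values of $\mathcal K$ changes by at most
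$$Cb^{-4}|\hat h|\int_{1/2}^\infty r^{-3/2}dr=O(b^{-4}|\hat h|).$$
This closes the bootstrap up to $r=c/|\hat h|$.

Beyond that radius, $\mathcal E$ changes by $O(b^{-4}|\hat h|^3)$, and $p$ and $W$ change by $O(b^{-4}|\hat h|^{3/2})$. Hence for $h>0$ the orbit escapes. For $h<0$ it reaches an apocentre, where $\mathcal E=\hat h(1+O(b^{-4}))$ and where $(p,W)$ is within $O(|\hat h|)$ of the limiting value for the parabolic orbit. That limiting value is $(G/b,e^{i\alpha^+})$.

The orbit then falls back. Over the return, $\mathcal K$ changes by $O(b^{-4})$. The orbit therefore passes a pericentre and crosses $\Sigma_b$, with $|h^-_{\rm new}|\le b^{-4}$ in the original units. The elapsed time is the Kepler period, up to a factor $1+o(1)$.

Now apply the same comparison backward in time from the new crossing, using the incoming half of the pseudo-homoclinic solution. The passage through pericentre takes a bounded rescaled time and is covered by Gronwall's inequality. We cannot have $h^-_{\rm new}\ge0$, since the backward orbit would then escape. Equating the two descriptions of $\mathcal K$ at the apocentre, and undoing the scaling, proves the lemma. ∎
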